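\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Khr}{\widetilde{Kh}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title{Rank inequalities in Khovanov homology and knot Floer homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the rank of the Khovanov homology of a knot bounds its Rasmussen invariant linearly, and its Lee torsion and Casson invariant polynomially. In particular, the rank bounds the genus of a strongly quasipositive knot, and only finitely many positive knots have a given rank. The proof uses two symmetries of a two-variable deformation of Khovanov homology.

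We also disprove the conjecture of Baldwin and Levine, which follows a proposal of Greene, that knot Floer homology has rank at least that of the Heegaard Floer homology of the branched double cover. It fails for $T(4,9)$, and it fails by an arbitrarily large factor for hyperbolic knots.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Khovanov homology, introduced in \cite{Kho00}, is a combinatorial link invariant built from the unoriented skein relation. Two Floer theoretic invariants have unoriented skein exact triangles as well. One is the Heegaard Floer homology of the branched double cover $\Sigma(K)$, by Ozsv\'ath and Szab\'o \cite{OS05a}. The other is knot Floer homology, by Manolescu \cite{Man07} and, in a form that matches Khovanov homology, by Nahm \cite{Nah25a}. For a knot $K\subset S^3$, the three ranks were expected to satisfy
\begin{equation}\label{eq:chain}
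\dim\Khr(K)\ \ge\ \dim\HFK(K)\ \ge\ \dim\HF(\Sigma(K)).
\end{equation}
The first inequality is Rasmussen's conjecture \cite{Ras05}, proven by Dowlin \cite{Dow24} over $\Q$ and by Nahm \cite{Nah25b} over $\F=\mathbb{Z}/2$. The second was conjectured over $\F$ by Baldwin and Levine \cite[Conjecture 1.4]{BL12}; see also Greene \cite{Gre13}. In this paper, we prove lower bounds for the rank of Khovanov homology that go beyond the first inequality, and we show that the second inequality is false.

\begin{defn}
For a knot $K$, let $s(K)$ be the Rasmussen invariant over $\Q$, let $J_K(t)$ be the Jones polynomial, and let $a_2(K)=\frac12\Delta_K''(1)$ be the Casson invariant. Let $L(K)$ be the $\Q$-dimension of the torsion submodule of the equivariant Khovanov homology given by the Lee deformation (Subsection \ref{sub:kh}).
\end{defn}

\begin{thm}\label{thm:main}
Let $K\subset S^3$ be a knot, and let $N=\dim_\Q\Khr(K;\Q)$ be the rank of its reduced Khovanov homology.\footnote{The rank over any field is at least the rank over $\Q$, so the bounds hold with $N$ taken over any field.} Then:
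\begin{enumerate}
\item $|s(K)|\le 5(N-1)$;
\item $L(K)\le\frac52(N^2-1)$;
\item $J_K(t)=1+(1-t)(1-t^3)P(t)$, where the absolute values of the coefficients of $P$ add up to less than $N^4$. In particular, $|a_2(K)|<N^4$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:genus}
If $K$ is quasipositive, then its slice genus is at most $\frac52(N-1)$. If $K$ is strongly quasipositive, then so is its Seifert genus. If $K$ is positive, then its crossing number is less than $4N^4$. Hence only finitely many positive knots have Khovanov homology of a given rank.
\end{cor}

Our second result settles the remaining half of (\ref{eq:chain}).

\begin{thm}\label{thm:cover}
For all $n\ge1$, the torus knot $K=T(4,4n+1)$ satisfies
\[
\dim_\F\HFK(K)=6n+1,\qquad \dim_\F\HF(\Sigma(K))\ge 2n^2+4n+1.
\]
In particular, the second inequality of (\ref{eq:chain}) fails for $T(4,9)$. Moreover, the ratio $\dim_\F\HF(\Sigma(K))/\dim_\F\HFK(K)$ is unbounded on hyperbolic knots.
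\end{thm}

Thus there is in general no spectral sequence from knot Floer homology to $\HF(\Sigma(K))$, although both receive one from Khovanov homology. Theorem \ref{thm:braids} shows that the failure occurs for large families of twisted braid closures.

\subsection{A two-variable complex}

Theorem \ref{thm:main} rests on the following structure theorem. We write bidegrees as $(h,q)$, where $h$ is the homological grading and $q$ is the quantum grading. Let $R=\Q[H,V]$, where $H$ has bidegree $(0,-2)$ and $V$ has bidegree $(-2,-6)$.

\begin{defn}
A \emph{connection} on a bigraded $R$-module is a $\Q[V]$-linear endomorphism $E$ of bidegree $(-2,-4)$ such that $E(Hx)=HE(x)+Vx$.
\end{defn}

\begin{thm}\label{thm:structure}
For every knot $K$, there is a finitely generated, free, bigraded complex $(C,d)$ over $R$, with $d$ of bidegree $(1,0)$, such that:
\begin{enumerate}
\item $C/V$ is the Lee deformation of the Khovanov complex of a diagram of $K$, viewed over $\Q[H]$;
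\item $C$ has a connection that commutes with $d$;
\item $C/(V-H^5)$ and $C/V$ are isomorphic as differential $\Q[H]$-modules graded by $q+2h$.
\end{enumerate}
\end{thm}

\begin{rem}
The complex $C$ is not new. The variable $V$ records Rasmussen's $E(-1)$ spectral sequence \cite{Ras15}, and $C$ is a finite model of the Rees construction of a variant of Ballinger's filtered complex \cite{Bal20}. We construct it from scratch, and we neither prove nor use that it is a knot invariant. Our contribution is (2) and (3). The connection is modeled on the operator $F_2$ of Gorsky, Hogancamp, and Mellit \cite{GHM24} in triply graded homology; compare also Sano's $y$-ification of Khovanov homology \cite{San26}.
\end{rem}

\subsubsection{The trefoil}
For the right-handed trefoil, $C$ is homotopy equivalent to the complex with generators $x,y,z$ in bidegrees $(0,2),(2,6),(3,8)$ and with $dx=Vz$, $dy=Hz$. The connection is given by $Ey=x$ and $Ex=Ez=0$.

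\subsubsection{Comparing with knot Floer homology}
The knot $T(p,p+1)$ has $s=p(p-1)$, while its knot Floer homology has rank $2p-1$ \cite{OS05b}. So no linear bound like Theorem \ref{thm:main} (1) holds for knot Floer homology, and the theorem does not follow from the first inequality of (\ref{eq:chain}).

\subsection{A word on the proof}

Modulo torsion, the homology of $C$ is a monomial ideal $I\subset R$. Since $R$ has global dimension two, the cycles of a minimal model of $C$ form a free module, and so $I$ has at most $(N+1)/2$ generators. The connection makes $I$ stable under $V\partial_H$, and a stable ideal with few generators contains a small power of $V$. Theorem \ref{thm:structure} (3) trades each $V$ for $H^5$, which bounds $s$.

Most of the work goes into Theorem \ref{thm:structure} (3). After inverting $H$, the deformation by $V$ is trivial. The point is to trivialize it with poles whose order is bounded independently of the knot. We do this by a map which is local on the cube of resolutions: its component along a face does not change the labels of the circles away from that face.

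Theorem \ref{thm:cover} is independent of the rest of the paper and is much simpler. The axis of a braid on an even number of strands has two lifts. So twisting is one Dehn filling downstairs and two Dehn fillings upstairs, and the ranks grow linearly and quadratically, respectively.

\subsection{Motivation}

A main reason for relating Khovanov homology to Floer homology is to learn what small Khovanov homology says about a knot. Kronheimer and Mrowka \cite{KM11} showed that only the unknot has $N=1$, and Baldwin and Sivek \cite{BS22} showed that Khovanov homology detects the trefoils. For general $N$, Hedden and Mark \cite{HM18} bounded the fractional Dehn twist coefficient of a braid on an odd number of strands by the rank of the Khovanov homology of its closure; see also Binns and Hubbard \cite{BH26}. These results use spectral sequences to Floer theories. To our knowledge, no bound for $s$, $L$, or $a_2$ in terms of $N$ was known.

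Note that the rank does not bound the gradings of Khovanov homology. Twisting the band of a nontrivial band sum preserves the rank and moves a summand arbitrarily far \cite{Wan22}. Theorem \ref{thm:main} says that the generator which defines $s$ cannot move far in this way.

\subsection{Future directions}

We do not know whether $N$ bounds the Seifert genus of an arbitrary knot. Our argument sees the genus only through $s$. We also do not know whether Theorem \ref{thm:main} (1) holds for the Rasmussen invariants in positive characteristic, where the proof of Lemma \ref{lem:minor} breaks down. Finally, the constant $5$ is probably not optimal. The knot $T(3,4)$, with $N=5$ and $s=6$, shows that it cannot be smaller than $3/2$.

\subsection{Organization}

Section \ref{sec:prelim} fixes conventions. In Section \ref{sec:complex}, we define $C$ and reduce Theorem \ref{thm:structure} to Claims \ref{claim:connection} and \ref{claim:split}. In Section \ref{sec:bounds}, we deduce Theorem \ref{thm:main}. The two claims are proven in Sections \ref{sec:connection} and \ref{sec:split}. We prove Theorem \ref{thm:cover} in Section \ref{sec:cover}.

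\section{Preliminaries}\label{sec:prelim}

\subsection{Khovanov homology}\label{sub:kh}

Fix a diagram of $K$ with at least one crossing, and mark an edge $e_0$. Let $n_\pm$ be the numbers of positive and negative crossings. The \emph{Lee deformation} $C_{Lee}$ is the cube of resolutions complex of the Frobenius algebra $\Q[U,X]/(X^2-U)$ over $\Q[U]$, whose comultiplication sends $1$ to $1\otimes X+X\otimes1$. Let $H$ act as $X$ on the marked circle.

Then $C_{Lee}$ is free over $\Q[H]$ on the \emph{states}. A state is a resolution $r$ with a label $1$ or $X$ on each unmarked circle. Its gradings are
\begin{equation}\label{eq:q}
h=|r|-n_-,\qquad q=|r|+n_+-2n_-+\#\{\text{labels }1\}-\#\{\text{labels }X\},
\end{equation}
and $q$ is even. The quotient $C_{Lee}/H$ computes $\Khr(K;\Q)$. By \cite{Lee05,Ras10,Kho06}, the homology of $C_{Lee}$ is the direct sum of one copy of $\Q[H]$, generated in bidegree $(0,s(K))$, and a torsion module. The dimension of the latter is $L(K)$. Mirroring $K$ preserves $N$ and negates $s$. We also use the classical identities $J_K'(1)=0$ and $J_K''(1)=-6a_2(K)$.

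\subsection{Koszul factorizations}

We follow \cite{KR08,KR07}. Our rings are polynomial rings over $\Q$ in a variable $U$ of degree $-4$ and some variables of degree $-2$. A \emph{factorization of $W$} is a graded free module with an endomorphism of degree $-3$ whose square is $W$. Tensor products and commutators follow the Koszul sign rule for the degree modulo $2$.

For $x$ of degree $-2$ and $y$ of degree $-4$, let $[x;y]$ be the factorization of $xy$ with basis $1,\theta$ in degrees $0,1$ and differential $\theta\mapsto x\cdot 1$, $1\mapsto y\theta$. The tensor product $\bigotimes_i[x_i;y_i]$ is the exterior algebra on the $\theta_i$. Its differential is $\partial_{\mathbf x}+\mathbf y\wedge$, where $\partial_{\mathbf x}$ is the Koszul differential of the $x_i$ and $\mathbf y=\sum y_i\theta_i$.

\begin{lem}\label{lem:koszul}
\begin{enumerate}
\item Adding a $\partial_{\mathbf x}$-boundary to $\mathbf y$ does not change the isomorphism type of $\bigotimes_i[x_i;y_i]$.
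\item If the $x_i$ are linearly independent, then the isomorphism type depends only on their span and on $\sum x_iy_i$.
\item If the $x_i$ and $y_i$ together form a regular sequence, then every odd closed endomorphism of $\bigotimes_i[x_i;y_i]$ is exact.
\end{enumerate}
\end{lem}

\begin{proof}
For $Q\in\Lambda^2$ of degree $0$, conjugation by $\exp(Q)\wedge$ adds $\partial_{\mathbf x}Q$ to $\mathbf y$. This gives (1). A linear change of the $\theta_i$ and the exactness of the Koszul complex then give (2). Finally, the endomorphism complex of $[x;y]$ has the basis $1,\theta,\theta^*,\theta\theta^*$, in which it is the Koszul complex of $(x,y)$. So in (3), the homology of the endomorphism complex is generated by the identity.
\end{proof}

\subsection{Retractions}

A \emph{retraction} of a complex $(M,d_0)$ onto a complex $M'$ consists of degree $0$ chain maps $\iota:M'\to M$ and $\pi:M\to M'$ and a homogeneous map $\eta:M\to M$ such that
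\[
\pi\iota=1,\qquad 1-\iota\pi=[d_0,\eta],\qquad \eta\iota=0,\qquad \pi\eta=0,\qquad \eta^2=0.
\]
The tensor product of two retractions has homotopy $\eta_1\otimes1+\iota_1\pi_1\otimes\eta_2$. The composite of two retractions has homotopy $\eta_1+\iota_1\eta_2\pi_1$.

We use the perturbation lemma \cite{Cra04} in the following form. Suppose that $M'$ has zero differential and that all of the above maps preserve an additional bounded grading $h$. Suppose that $f$ raises $h$ by one and $(d_0+f)^2=0$. Put
\begin{equation}\label{eq:hpl}
\iota'=\sum_{j\ge0}(-\eta f)^j\iota,\qquad \pi'=\sum_{j\ge0}\pi(-f\eta)^j,\qquad d^\circ=\pi f\iota'.
\end{equation}
Then $(d^\circ)^2=0$, the maps $\iota'$ and $\pi'$ are chain maps between $(M',d^\circ)$ and $(M,d_0+f)$, and $\pi'\iota'=1$.

\section{The two-variable complex}\label{sec:complex}

Shade the diagram like a checkerboard, and orient each edge as the boundary of the adjacent shaded region. The four half-edges at a crossing point alternately in and out, so every circle of every resolution is coherently oriented.

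Let $S=\Q[U,X_e]$, with one variable $X_e$ for each edge $e$, and write $H=X_{e_0}$. For a half-edge $i$ of $e$, let $a_i=X_e$ if it points away from its crossing, and let $a_i=-X_e$ otherwise. Let $p(a)=a^3/3-Ua$. To an arc joining two half-edges with variables $a,b$, we assign the following factorization of $p(a)+p(b)$:
\[
A(a,b)=\bigl[\,a+b\,;\ \tfrac13(a^2-ab+b^2)-U\,\bigr].
\]

\subsection{Crossings}

Number the half-edges at a crossing cyclically, so that the $0$-resolution joins $1$ to $2$ and $3$ to $4$. In this subsection, we work over $\Q[U,a_1,\dots,a_4]$ with independent variables $a_i$. Put
\[
\ell=a_1+a_2+a_3+a_4,\qquad u=a_1+a_2,\qquad v=a_2+a_3,\qquad w=a_1+a_3.
\]
Since $a_1^3+a_2^3+a_3^3=(a_1+a_2+a_3)^3-3uvw$, we have $\sum p(a_i)=\ell m-uvw$ for some polynomial $m$. By Lemma \ref{lem:koszul} (2), we can fix isomorphisms
\begin{align*}
A_0&:=A(a_1,a_2)\otimes A(a_3,a_4)\cong[\ell;m]\otimes[u;-vw],\\
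A_1&:=A(a_2,a_3)\otimes A(a_4,a_1)\cong[\ell;m]\otimes[v;-uw].
\end{align*}
Denote both differentials by $d_0$. The \emph{saddle} $f:A_0\to A_1$ is the identity of $[\ell;m]$ tensored with the map $\theta\mapsto1$, $1\mapsto w\theta$. It has degree $-1$ and anticommutes with $d_0$. The same formula defines $f':A_1\to A_0$, and $f'f=w$.

The factorization of the crossing is $F=A_0\oplus A_1$ with differential $d_0+f$, where we shift the degree of $A_1$ by $-2$.

\begin{lem}\label{lem:crossing}
Multiplication by $a_1+a_3$ and by $a_2+a_4$ is null-homotopic on $F$. Every odd closed endomorphism of $F$ is exact.
\end{lem}

\begin{proof}
Cancel the component $\theta\mapsto1$ of $f$. This shows that, up to a shift, $F$ is homotopy equivalent to $[\ell;m]\otimes[w;-uv]\cong A(a_1,a_3)\otimes A(a_2,a_4)$. The first statement follows. The second follows from Lemma \ref{lem:koszul} (3), since $a_1^2-U,\ a_2^2-U$ is a regular sequence in $\Q[U,a_1,a_2]$.
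\end{proof}

\subsection{Circles}

Consider a circle of a resolution, with edge variables $X_1,\dots,X_k$ in cyclic order. Let $O$ be the tensor product over $\Q[U,X_1,\dots,X_k]$ of the factorizations of its arcs. It is a chain complex. We use $O$ to denote the circle as well.

\begin{lem}\label{lem:circle}
$O\cong[X_2-X_1;0]\otimes\cdots\otimes[X_k-X_{k-1};0]\otimes[0;X_1^2-U]$.
\end{lem}

\begin{proof}
Here $x_i=X_{i+1}-X_i$ with cyclic indices, and every $y_i$ is congruent to $X_1^2-U$ modulo $(x_1,\dots,x_{k-1})$. Replace $\theta_k$ by $\Theta=\sum\theta_i$. Then $\partial_{\mathbf x}\Theta=0$, and
\[
\mathbf y-(X_1^2-U)\Theta=\sum_{i<k}(y_i-y_k)\theta_i+(y_k-X_1^2+U)\Theta.
\]
The sum over $i<k$ is a Koszul cycle for the regular sequence $x_1,\dots,x_{k-1}$, so it is a boundary. The last term is a boundary because its coefficient lies in $(x_1,\dots,x_{k-1})$. Apply Lemma \ref{lem:koszul} (1).
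\end{proof}

So the homology of $O$ is $\Q[U,X]/(X^2-U)$, with every $X_i$ acting as $X$. It is generated by the cycle $\omega_O$ of degree $1$ that corresponds to $\Theta$. Note that $\omega_O$ belongs to a basis of $O$.

For each unmarked circle $O$, fix a $\Q[U]$-linear retraction onto its homology $\Q[U]\{1,X\}$, with inclusion $\iota_O$. For each marked circle, take $X_1=H$ and fix a $\Q[U,H]$-linear retraction onto $[0;H^2-U]$. Also fix a $\Q[H]$-linear retraction of $[0;H^2-U]$ onto its homology $\Q[H]$. All of these exist by Lemma \ref{lem:circle} and division with remainder.

\subsection{The cube}

Let $\CC=\bigotimes_cF_c$ be the tensor product over $S$ of the factorizations of the crossings. Its differential is $D=\sum_cD_c=d_0+f$, where $f$ is now the sum of the saddles. Each edge contributes $p(X_e)+p(-X_e)=0$ to $D^2$, so $D^2=0$.

We have $\CC=\bigoplus_r\CC_r$, where $(\CC_r,d_0)$ is the tensor product over $\Q[U]$ of the complexes of the circles of $r$. Tensor the retractions of the circles, and then retract $[0;H^2-U]$. This gives a $\Q[H]$-linear retraction $(\iota,\pi,\eta)$ of $(\CC,d_0)$ onto the free $\Q[H]$-module $C^\circ$ on the states. The side conditions of a retraction give the following property.
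\begin{itemize}
\item[($*$)] Let $O$ be an unmarked circle of $r$, write $\CC_r=\CC'\otimes O$, and let $y\in\{1,X\}$. The subspace $\CC'\otimes\iota_O(y)$ is preserved by $\eta$, and it contains the image under $\iota$ of every state on $r$ that labels $O$ by $y$.
\end{itemize}

Formula (\ref{eq:hpl}) gives a differential $d^\circ=d_1+d_2+\cdots$ on $C^\circ$, where $d_j$ raises $h$ by $j$. By (\ref{eq:q}), the degree on $C^\circ$ is $q-3h$ up to an overall shift. Since $q$ is even, even maps change $h$ by even amounts, and odd maps change $h$ by odd amounts. So $d_j=0$ for even $j$, and $d_{2i+1}$ has bidegree $(2i+1,6i)$.

\begin{lem}\label{lem:lee}
After rescaling the states on each resolution by a nonzero constant, $(C^\circ,d_1)$ is $C_{Lee}$.
\end{lem}

\begin{proof}
The components of $d_1$ are the $S$-linear maps that the saddles induce on $d_0$-homology. They are nonzero, because $f'f=w$ and $w$ has the form $\pm(X_e+X_{e'})$, which acts nontrivially on homology.

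For degree reasons, a merge sends the generator to a scalar multiple of the generator, and a split sends it to a linear form times the generator. If $X',X''$ are the variables of the two new circles, then this linear form is killed by $X'-X''$, so it is a multiple of $X'+X''$. Hence each component of $d_1$ is a nonzero multiple of the corresponding component in $C_{Lee}$.

In both complexes the squares anticommute, and the composite along two sides of a square is nonzero. So the multiples form a $\Q^\times$-valued $1$-cocycle on the cube, which is a coboundary.
\end{proof}

\begin{defn}
Let $C=C^\circ\otimes\Q[V]$, with differential $d=\sum_{i\ge0}V^id_{2i+1}$.
\end{defn}

Theorem \ref{thm:structure} reduces to the following two claims.

\begin{claim}\label{claim:connection}
There is a $\Q$-linear chain map $\nabla$ from $(C^\circ,d^\circ)$ to itself that has degree $2$, satisfies $[\nabla,H]=1$, and lowers $h$ by at most $2$.
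\end{claim}

\begin{claim}\label{claim:split}
There is an automorphism $\varphi=1+\varphi_2+\varphi_4+\cdots$ of $C^\circ/(H-1)$ such that $\varphi d^\circ=d_1\varphi$. Here $\varphi_j$ raises $h$ by $j$, and it sends a state of quantum grading $q$ to a combination of states of quantum grading at least $q-2j$.
\end{claim}

\begin{proof}[Proof of Theorem \ref{thm:structure} assuming Claims \ref{claim:connection} and \ref{claim:split}]
Part (1) is Lemma \ref{lem:lee}.

For (2), write $\nabla=\sum_{i\ge-1}\nabla_{2i}$, where $\nabla_{2i}$ raises $h$ by $2i$, and let $E=\sum V^{i+1}\nabla_{2i}$. Split the identities $[\nabla,d^\circ]=0$ and $[\nabla,H]=1$ according to $h$. We get $[E,d]=0$ and $[E,H]=V$. Since $\nabla_{2i}$ has bidegree $(2i,6i+2)$, the map $E$ has bidegree $(-2,-4)$.

For (3), let $\widetilde\varphi_j$ be the $\Q[H^{\pm1}]$-linear map of degree $0$ that specializes to $\varphi_j$ at $H=1$, where $\varphi_0=1$. By homogeneity, $\widetilde\varphi=\sum\widetilde\varphi_j$ satisfies $\widetilde\varphi d^\circ=d_1\widetilde\varphi$. A matrix entry of $\widetilde\varphi_{2i}$ that changes $q$ by $a\ge-4i$ is a scalar multiple of $H^{(a-6i)/2}$, and this exponent is at least $-5i$. Therefore
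\[
\psi=\sum_{i\ge0}H^{5i}\widetilde\varphi_{2i}
\]
is defined over $\Q[H]$. It is unipotent and preserves $q+2h$. Splitting $\widetilde\varphi d^\circ=d_1\widetilde\varphi$ according to $h$ gives $\psi\circ\sum_iH^{5i}d_{2i+1}=d_1\psi$.
\end{proof}

\section{Bounds from the rank}\label{sec:bounds}

The bidegrees of $H$ and $V$ are independent, so every homogeneous element of $R$ is a scalar multiple of a monomial. The next lemma generalizes the familiar description of Borel-fixed ideals in two variables in characteristic zero.

\begin{lem}\label{lem:minor}
Let $G$ and $G'$ be free bigraded $R$-modules of finite ranks $g$ and $g'$, each with a connection. Let $\alpha:G'\to G$ be a homogeneous $R$-linear map that commutes with the connections. If the ideal of $k\times k$ minors of $\alpha$ contains a power of $H$, then it contains $V^{k(g-k)+k(g'-k)}$.
\end{lem}

\begin{proof}
The grading $\delta=q/2-h$ is preserved by a connection and is lowered by both $H$ and $V$. Order a homogeneous basis $b_1,\dots,b_g$ of $G$ by decreasing $\delta$, breaking ties by increasing $h$. Suppose that $b_j$ appears in $Eb_i$. If its coefficient is not constant, then $\delta(b_j)>\delta(b_i)$. Otherwise $\delta(b_j)=\delta(b_i)$ and $h(b_j)=h(b_i)-2$. In both cases $j<i$. So $E=V\partial_H+M$ for a strictly upper triangular matrix $M$. Define $M'$ for $G'$ in the same way. Then
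\[
V\partial_H\alpha=\alpha M'-M\alpha.
\]

Define the \emph{height} of a $k\times k$ minor to be the sum of its column indices minus the sum of its row indices. The heights lie in an interval of length $k(g-k)+k(g'-k)$. By the displayed equation, $V\partial_H$ sends each minor into the ideal generated by the minors of smaller height.

Suppose that a minor is a nonzero multiple of $H^aV^b$ with $a>0$. Then $aH^{a-1}V^{b+1}$ lies in that monomial ideal. So some nonzero minor of smaller height has $V$-exponent at most $b+1$. Start with a minor that is a nonzero multiple of a power of $H$, and iterate. After at most $k(g-k)+k(g'-k)$ steps we reach a minor with $a=0$, and its $V$-exponent is at most the number of steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:structure}]
Split off the contractible summands of $C$, so that $d$ vanishes modulo $(H,V)$. Then $C$ has rank $N=2n+1$. It still has a connection commuting with $d$, obtained by composing $E$ with the inclusion and the projection. Also, $C/(V-H^5)$ and $C/V$ still have isomorphic homology. We write $L=L(K)$.

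\emph{The Lee torsion.} Let $\mathfrak d$ be the ideal of $n\times n$ minors of $d$. The homology of $C/V$ has rank one and has torsion of dimension $L$. By the Smith normal form, the image of $\mathfrak d$ in $R/V$ is $(H^L)$. For the same reason, its image in $R/(V-H^5)$ is $(H^L)$. Since $\mathfrak d$ is a monomial ideal, the first fact gives $H^L\in\mathfrak d$. Lemma \ref{lem:minor} then gives $V^{2n(n+1)}\in\mathfrak d$, and the second fact gives
\begin{equation}\label{eq:L}
L\le10n(n+1)=\tfrac52(N^2-1).
\end{equation}

\emph{The homology of $C$.} Since $\mathfrak d$ contains powers of both variables and $d^2=0$, the map $d$ has rank exactly $n$ at every point of $\operatorname{Spec}R$ other than the origin. So away from the origin, the homology $\HH$ of $C$ is locally free of rank one and commutes with specialization. Hence its torsion submodule $T$ is finite dimensional. The double dual of $\HH$ is free on a homogeneous element $\omega$, and $\HH/T=I\omega$ for a monomial ideal $I$ of finite codimension.

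We claim that $\omega$ has bidegree $(0,0)$. For large $j$, a cycle representing $H^j\omega$ generates the homology at $(H,V)=(1,0)$. This is the Lee homology, which lies in $h=0$. So $h(\omega)=0$. Next, take graded Euler characteristics $\chi=\sum(-1)^ht^{-q/2}\dim$. Since $\chi(R)=(1-t)^{-1}(1-t^3)^{-1}$, we obtain
\begin{equation}\label{eq:jones}
J_K(t^{-1})=t^{-q(\omega)/2}+(1-t)(1-t^3)\bigl(\chi(T)-\chi(R\omega/I\omega)\bigr).
\end{equation}
Now $J_K'(1)=0$ gives $q(\omega)=0$.

The connection descends to $I\omega$. If $V^j\in I$, then $E(V^j\omega)=0$, because $R$ has no nonzero element in the bidegree of $V^{j+1}H^{-1}$. For $x\in I$, this gives $V^jE(x\omega)=E(xV^j\omega)=V^{j+1}(\partial_Hx)\omega$. So $E$ acts on $I\omega$ as the restriction of the connection $V\partial_H$ on $R\omega$.

\emph{The Rasmussen invariant.} The ring $R$ has global dimension two, so the kernel of a homogeneous map between free $R$-modules of finite rank is free. Hence $Z=\ker d$ is free of rank $n+1$. Apply Lemma \ref{lem:minor} with $k=1$ to the map $Z\to R\omega$, whose image is $I\omega$. We get $V^n\in I$.

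A cycle representing $V^n\omega$ has $q+2h=-10n$. It generates the homology at $(H,V)=(1,1)$, so it is not torsion in the homology of $C/(V-H^5)$. Hence the homology of $C/V$ has a non-torsion class with $q+2h=-10n$. Every homogeneous non-torsion class there has $q+2h\le s(K)$. Therefore $s(K)\ge-10n=-5(N-1)$. The same argument for the mirror proves (1).

\emph{The Jones polynomial.} The kernel $Z_0$ of $Z\to R\omega$ is free of rank $n$, and $T$ is the cokernel of $d:C\to Z_0$. The ideal of $n\times n$ minors of this map annihilates $T$, and it contains a power of $H$ since $T$ is finite dimensional. So $V^{n(n+1)}T=0$ by Lemma \ref{lem:minor}. Together with $V^n\in I$, this gives
\[
\dim T+\dim R/I\le n(n+1)\bigl(\dim T/VT+\dim R/(I,V)\bigr).
\]
The module $\HH/V\HH$ embeds in the homology of $C/V$, and there is an exact sequence
\[
0\to T/VT\to\HH/V\HH\to I/VI\to0.
\]
The torsion submodule of $I/VI$ is isomorphic to the kernel of $V$ on $R/I$, which has dimension $\dim R/(I,V)$. Hence $\dim T/VT+\dim R/(I,V)\le L$. By (\ref{eq:L}),
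\[
\dim T+\dim R/I\le10n^2(n+1)^2=\tfrac58(N^2-1)^2<N^4.
\]
With (\ref{eq:jones}), this bounds the coefficients of $P$. Finally, $J_K''(1)=6P(1)$, so $a_2(K)=-P(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:genus}]
For a quasipositive knot, $s$ is twice the slice genus, and for a strongly quasipositive knot it is twice the Seifert genus \cite{Pla06,Shu07}. A positive knot has crossing number at most $4a_2$ \cite{Sto03}.
\end{proof}

\section{Local computation for Claim \ref{claim:connection}}\label{sec:connection}

Orient $K$ so that it agrees with the checkerboard orientation on $e_0$. Let $e_0,e_1,\dots,e_k=e_0$ be the edges in the order in which $K$ traverses them. Put $x_t=X_{e_t}$ if the two orientations agree on $e_t$, and $x_t=-X_{e_t}$ otherwise. Thus $x_0=x_k=H$.

For $1\le t\le k$, the $t$th \emph{passage} goes from $e_{t-1}$ to $e_t$ through a crossing $c$, and we write $t\in c$. Its two half-edges are opposite, and their variables are $-x_{t-1}$ and $x_t$. So
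\[
D_c^2=\sum_{t\in c}\bigl(p(x_t)-p(x_{t-1})\bigr).
\]
By Lemma \ref{lem:crossing}, there is an endomorphism $\xi_t$ of $F_c$ of degree $1$ with $[D_c,\xi_t]=x_t-x_{t-1}$.

Let $\tau=\sum_{t=1}^k\partial/\partial x_t$. The derivations $\tau$ and $\partial_U$ act on $\CC$ through the coefficients in the standard basis. Differentiating the formula for $D_c^2$ gives
\[
[D_c,\tau(D_c)]=\sum_{t\in c}(x_t^2-x_{t-1}^2),\qquad [D_c,\partial_U(D_c)]=-\sum_{t\in c}(x_t-x_{t-1}).
\]
These identities already hold over $\Q[U,a_1,\dots,a_4]$, where $\tau$ is the derivation with $\tau(a_i)=1$ for the half-edges along which $K$ leaves $c$, and $\tau(a_i)=-1$ for the other two. By Lemma \ref{lem:crossing}, there are homogeneous even endomorphisms $\beta_c,\beta_c'$ of $F_c$ with
\[
\tau(D_c)=\sum_{t\in c}(x_t+x_{t-1})\xi_t+[D_c,\beta_c],\qquad \partial_U(D_c)=-\sum_{t\in c}\xi_t+[D_c,\beta_c'].
\]
Let $\beta=\sum_c(\beta_c+2H\beta_c')$. Summing over the crossings gives
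\[
[\tau+2H\partial_U,D]=\sum_t(x_t+x_{t-1}-2H)\xi_t+[D,\beta].
\]
On the other hand, for $\Xi=\sum_{t<t'}\xi_t\xi_{t'}$, the sums telescope:
\[
[D,\Xi]=\sum_t\bigl((x_{t-1}-x_0)-(x_k-x_t)\bigr)\xi_t=\sum_t(x_t+x_{t-1}-2H)\xi_t.
\]

Therefore $\widetilde\nabla=\tau+2H\partial_U+\Xi+\beta$ commutes with $D$. It has degree $2$, and $[\widetilde\nabla,H]=1$. An endomorphism of a single $F_c$ changes $h$ by at most $1$, so $\widetilde\nabla$ lowers $h$ by at most $2$.

The maps $\iota'$ and $\pi'$ of (\ref{eq:hpl}) are $\Q[H]$-linear chain maps of degree $0$. They do not lower $h$, and $\pi'\iota'=1$. So $\nabla=\pi'\widetilde\nabla\iota'$ proves Claim \ref{claim:connection}. \qed

\section{Local computation for Claim \ref{claim:split}}\label{sec:split}

We define $\varphi$ by evaluating at the critical points of $p$ and then applying two projections.

A \emph{coloring} is a function $\epsilon$ from the edges to $\{\pm1\}$ with $\epsilon(e_0)=1$. A superscript $\epsilon$ denotes evaluation at $U=1$ and $X_e=\epsilon(e)$. An arc is \emph{matched} if its two edges have the same color. A resolution, of one crossing or of the whole diagram, is \emph{matched} if all of its arcs are. On a matched arc we have $a=-b=\pm1$, so the differential of $A(a,b)^\epsilon$ vanishes.

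\subsection{Discarding the unmatched resolutions}

For a crossing $c$, let $\overline F_c^{\,\epsilon}$ be the sum of those $A_j^\epsilon$ that are matched. We define its differential and an even map $\rho_c:F_c^\epsilon\to\overline F_c^{\,\epsilon}$ that commutes with the differentials. Both depend only on the four colors at $c$.
\begin{itemize}
\item If both resolutions are matched, then the four colors agree, and we call $c$ \emph{monochrome}. The differential is $f$, and $\rho_c$ is the identity.
\item If only $A_0$ is matched, then the differential is zero, and $\rho_c$ is the projection.
\item If only $A_1$ is matched, then the differential is zero. Here $u=\pm2$, so there is an odd map $\kappa$ on $A_0^\epsilon$ with $[d_0,\kappa]=1$. Let $\rho_c(x,y)=y-f\kappa x$. Since $d_0=0$ on $A_1^\epsilon$, we have
\[
\rho_cD_c(x,y)=fx-f\kappa d_0x=fd_0\kappa x=-d_0f\kappa x=0.
\]
\item If neither is matched, then $\rho_c=0$.
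\end{itemize}
The tensor product of the $\rho_c$ is a chain map
\[
\rho:\CC^\epsilon\to\overline\CC^{\,\epsilon}:=\bigoplus_{r\ \mathrm{matched}}\CC_r^\epsilon.
\]
The differential $\bar f$ of the target is the sum of the saddles at the monochrome crossings.

\subsection{Projecting onto a line}

For a half-edge $i$, let $\gamma_i$ be the odd operator $\partial d_0/\partial a_i$ on $\overline\CC^{\,\epsilon}$. Here we treat the half-edge variables as independent, differentiate, and then evaluate. On each resolution, $\gamma_i$ acts only on the arc that contains $i$.

Recall that $d_0$ vanishes on $\overline\CC^{\,\epsilon}$. So differentiating $d_0^2=\sum p(a_i)$ twice gives
\[
\gamma_i^2=a_i,\qquad \gamma_i\gamma_{i'}=-\gamma_{i'}\gamma_i\quad\text{for }i\ne i'.
\]
Similarly, differentiating $d_0f+fd_0=0$ at each monochrome crossing shows that $\gamma_i$ anticommutes with $\bar f$.

Let $e$ be an edge with half-edges $i,i'$, where $a_i=X_e$ and $a_{i'}=-X_e$. Put $\Gamma_e=\epsilon(e)\gamma_i\gamma_{i'}$. The $\Gamma_e$ are even commuting involutions, and they commute with $\bar f$. Hence
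\[
\Pi=\prod_e\frac{1+\Gamma_e}2
\]
is an idempotent chain map. On each resolution, it is the tensor product of idempotents $\Pi_O$, one for each circle.

\begin{lem}\label{lem:line}
Let $\epsilon$ be constant on a circle $O$. Then the image of $\Pi_O$ is the line spanned by $\omega_O^\epsilon$.
\end{lem}

\begin{proof}
If $O$ has $k$ edges, then $O^\epsilon$ has dimension $2^k$. The invertible operator $\gamma_i$ anticommutes with the involution of its own edge and commutes with the others. So the $2^k$ joint eigenspaces of the involutions are isomorphic, and each is a line.

Differentiate $d_0\omega_O=0$ with respect to $X_e$ and evaluate. We get $(\gamma_i-\gamma_{i'})\omega_O^\epsilon=0$, and so $\Gamma_e\omega_O^\epsilon=\epsilon(e)\gamma_i^2\omega_O^\epsilon=\omega_O^\epsilon$. Finally, $\omega_O^\epsilon\neq0$ because $\omega_O$ belongs to a basis.
\end{proof}

Composing the above maps gives an even chain map
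\[
\Phi:\bigl(C^\circ/(H-1),d^\circ\bigr)\to\Bigl(\bigoplus_\epsilon\Pi\,\overline\CC^{\,\epsilon},\bar f\Bigr),\qquad \Phi(x)=\bigl(\Pi\rho((\iota'x)^\epsilon)\bigr)_\epsilon.
\]
It does not lower $h$. Let $\Phi_0$ be the part that preserves $h$.

View a state $x$ on $r$ as a monomial in the variables of the unmarked circles, and let $\omega_r=\bigotimes_O\omega_O$. The cycle $\iota x$ differs from $x\omega_r$ by a $d_0$-boundary, and such boundaries evaluate to zero when $r$ is matched. So the $\epsilon$-component of $\Phi_0(x)$ is $x(\epsilon)\,\omega_r^\epsilon$ if $\epsilon$ is constant on each circle of $r$, and is zero otherwise. The squarefree monomials in $m$ variables form a basis of the functions on $\{\pm1\}^m$. By Lemma \ref{lem:line}, $\Phi_0$ is therefore an isomorphism.

The lowest order part of $\Phi d^\circ=\bar f\Phi$ is $\Phi_0d_1=\bar f\Phi_0$. So $\varphi=\Phi_0^{-1}\Phi$ satisfies $\varphi d^\circ=d_1\varphi$. Since $\varphi$ is even, it has the form $1+\varphi_2+\varphi_4+\cdots$.

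\subsection{The map \texorpdfstring{$\varphi$}{phi} is local}

Let $r\le r'$ be resolutions that differ at $j$ crossings, which we call \emph{active}. A circle of $r$ is \emph{passive} if it passes through no active crossing. A passive circle is a circle of every resolution between $r$ and $r'$.

\begin{lem}\label{lem:local}
Let $x$ be a state on $r$, and let $O$ be an unmarked passive circle with label $y$. Then every state on $r'$ that appears in $\varphi(x)$ labels $O$ by $y$.
\end{lem}

\begin{proof}
Let $r\le r''\le r'$. The $r''$-component of $\iota'x$ is obtained from $\iota x$ by applying $\eta$ and saddles at active crossings. These saddles do not involve $O$. By ($*$), this component has the form $z\otimes\iota_O(y)$, where $z$ does not involve the edge variables of $O$.

Let $\epsilon$ be constant on each circle of $r'$, and consider the component of $\rho$ from $r''$ to $r'$. It is the identity at each crossing where $r''$ and $r'$ agree. The other crossings are active, so their edges are not on $O$. Hence this component acts as the identity on $O^\epsilon$ and does not depend on the color of $O$. Also, $\Pi$ is a tensor product over the circles, and $\iota_O(y)^\epsilon=y(\epsilon)\,\omega_O^\epsilon$.

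So the coefficient of $\omega_{r'}^\epsilon$ in $\Phi(x)$ is $y(\epsilon)$ times a function of the colors of the other circles. Applying $\Phi_0^{-1}$ proves the lemma.
\end{proof}

\subsection{Completing the proof}

The $j$ saddles form a cobordism from $r$ to $r'$. Discard the annuli swept out by the passive circles. The remaining surface has Euler characteristic $-j$ and at most $j$ components, so it has at most $3j$ boundary circles.

Now use (\ref{eq:q}) to compare a state $x$ on $r$ with a state on $r'$ that appears in $\varphi_j(x)$. The term $|r|$ increases by $j$. The passive circles contribute the same amount to both states, by Lemma \ref{lem:local}. Each of the at most $3j$ other circles of $r$ and $r'$ contributes at least $-1$ to the difference. So $q$ drops by at most $2j$. This proves Claim \ref{claim:split}, and hence Theorems \ref{thm:structure} and \ref{thm:main}. \qed

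\section{Branched double covers}\label{sec:cover}

In this section, we work over $\F$ and write $\|Y\|=\dim\HF(Y)$. We use two known results.

The first is Ozsv\'ath and Szab\'o's integer surgery exact triangle \cite[Section 6]{OS11}, in the hat version. For a knot with framing $\lambda$ and meridian $\mu$ in a rational homology sphere $Y$, it relates the Floer homologies of the $\lambda$-surgery and the $(\lambda+n\mu)$-surgery to $n$ copies of $\HF(Y)$.\footnote{The case $n=2$ is the companion of the $2$-surgery exact triangle of \cite{Nah25a}.} Let $M$ have torus boundary, let $\alpha,\alpha'$ be a basis of $H_1(\partial M)$, and suppose that the filling $M(\alpha)$ is a rational homology sphere. The triangle gives
\begin{equation}\label{eq:triangle}
n\|M(\alpha)\|\le\|M(\alpha')\|+\|M(\alpha'+n\alpha)\|\qquad\text{for } n\ge1.
\end{equation}

The second is Hedden and Mark's bound \cite[Theorem 1]{HM18}. If $Y$ has an open book with connected binding and fractional Dehn twist coefficient $c$, then
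\begin{equation}\label{eq:hm}
|c|\le\tfrac12\bigl(\|Y\|-|\operatorname{Tor}H_1(Y)|\bigr)+1.
\end{equation}

Let $\beta$ be a braid on $2m\ge4$ strands whose closure is a knot. Let $K_n$ be the closure of $\beta\Delta^{2n}$, where $\Delta^2$ is the full twist. The double cover of the disk branched at $2m$ points has genus $m-1$ and two boundary circles. The braid $\beta$ lifts to a mapping class $\phi$ of this surface, and $\Delta^2$ lifts to the product $t_1t_2$ of the two boundary twists.

Let $Y_{a,b}$ be the open book with monodromy $\phi\,t_1^at_2^b$. Then $\Sigma(K_n)=Y_{n,n}$. The manifold $Y_{a,b}$ is obtained from the complement of the binding of $Y_{0,0}$ by filling the slopes $\mu_1-a\lambda_1$ and $\mu_2-b\lambda_2$, where the $\mu_i$ are the meridians and the $\lambda_i$ are the page framings.

\subsection{Torus knots}

Take $\beta=\sigma_1\sigma_2\sigma_3$, so that $K_n=T(4,4n+1)$. Then $Y_{0,0}=S^3$, and the page is a linear plumbing of three positive Hopf bands. The binding is $T(2,4)$, which consists of two unknots with linking number $2$, each with page framing $-2$. For $a,b\ge0$, it follows that
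\[
|H_1(Y_{a,b})|=(2a+1)(2b+1)-4ab=2a+2b+1.
\]
Moreover, $Y_{a,0}$ and $Y_{0,b}$ are lens spaces, so $\|Y_{a,0}\|=2a+1$ and $\|Y_{0,b}\|=2b+1$.

Apply (\ref{eq:triangle}) with $n=2$, $\alpha=\mu_1-a\lambda_1$, and $\alpha'=-\mu_1+(a-1)\lambda_1$. We get
\[
2\|Y_{a,b}\|\le\|Y_{a-1,b}\|+\|Y_{a+1,b}\|.
\]
So $\|Y_{a,b}\|$ is convex in $a$, and likewise in $b$, for $a,b\ge0$.

A cyclic branched cover of a torus knot is an L-space only if its fundamental group is finite \cite{GL14}. So $Y_{1,1}=\Sigma(2,4,5)$ is not an L-space, and by parity $\|Y_{1,1}\|\ge7$. Convexity in $b$ gives $\|Y_{1,b}\|\ge4b+3$. Convexity in $a$ then gives
\[
\|Y_{a,b}\|\ge(2b+1)+a(2b+2).
\]
In particular, $\|\Sigma(K_n)\|\ge2n^2+4n+1$.

The rank of the knot Floer homology of a torus knot is the number of nonzero coefficients of its Alexander polynomial \cite{OS05b}. For $K_n$, this polynomial is $(1-t)\sum t^i$, where $i$ ranges over the semigroup generated by $4$ and $4n+1$. The semigroup consists of $3n$ finite runs of consecutive integers, starting at $0,4,\dots,12n-4$, and one infinite run. So $\dim\HFK(K_n)=6n+1$. This proves the first part of Theorem \ref{thm:cover}.

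\subsection{Twisted braid closures}

\begin{thm}\label{thm:braids}
Let $\beta$ be a braid on $2m\ge4$ strands whose closure is a knot. Suppose that $1$ is not an eigenvalue of $\phi$ on the first homology of the closed surface obtained by capping off the page. Then there is a constant $B$ such that, for all $n\ge1$,
\[
\dim\HFK(K_n)\le Bn,\qquad \dim\HF(\Sigma(K_n))\ge2n^2-Bn.
\]
\end{thm}

\begin{proof}
The knot $K_n$ is obtained from $K_0$ by $-1/n$-surgery on the braid axis. Choose a doubly pointed Heegaard diagram for $K_0$ that is adapted to surgery on the axis, so that one attaching circle is a meridian of the axis. A diagram for $K_n$ is obtained by twisting this circle $n$ times along a fixed longitude. The number of generators is $O(n)$, which gives the first bound.

Let $Z_b$ be obtained by filling the slopes $\lambda_1$ and $\mu_2-b\lambda_2$. It has an open book with connected binding, given by capping off the first boundary circle of the page. Its first homology is the cokernel of $\phi_*-1$ on the homology of the closed surface, which is finite by hypothesis. The page has positive genus, so the fractional Dehn twist coefficient is $b$ plus a constant. By (\ref{eq:hm}), $\|Z_b\|\ge2b-O(1)$.

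The ordinary surgery exact triangle bounds $\|Y_{0,b+1}\|-\|Y_{0,b}\|$ independently of $b$, so $\|Y_{0,n}\|=O(n)$. Now (\ref{eq:triangle}) with $\alpha=-\lambda_1$ and $\alpha'=\mu_1$ gives
\[
\|Y_{n,n}\|\ge n\|Z_n\|-\|Y_{0,n}\|\ge2n^2-O(n).\qedhere
\]
\end{proof}

To finish the proof of Theorem \ref{thm:cover}, take the pseudo-Anosov braid $\beta=\sigma_1\sigma_2^{-1}\sigma_3$. Its lift acts on the homology of the torus by $\left(\begin{smallmatrix}2&3\\1&2\end{smallmatrix}\right)$, so Theorem \ref{thm:braids} applies. By Thurston's theorems on mapping tori and on Dehn filling, the union of $K_0$ and the axis is hyperbolic, and $K_n$ is hyperbolic for all large $n$. \qed

\end{document}
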